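\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\def\C{\mathcal C}
\def\H{\mathcal H}
\def\I{\mathcal I}
\def\J{\mathcal J}
\def\K{\mathcal K}
\def\L{\mathcal L}
\def\N{\mathcal N}
\def\O{\mathcal O}
\def\S{\mathcal S}
\def\T{\mathcal T}
\def\Y{\mathcal Y}
\def\Z{\mathcal Z}
\def\B{\mathfrak B}
\def\M{\overline{\mathcal M}}
\def\CC{\mathbb C}
\def\ZZ{\mathbb Z}
\def\s{\mathsf s}
\def\z{\zeta}
\def\e{\epsilon}
\def\lan{\langle}
\def\ran{\rangle}
\def\ev{\operatorname{ev}}
\def\td{\operatorname{td}}
\def\ch{\operatorname{ch}}
\def\rk{\operatorname{rk}}
\def\fake{\mathrm{fake}}
\def\vir{\mathrm{vir}}
\def\hat{\widehat}
\def\tilde{\widetilde}

\title[Quantum HRR for symplectic manifolds]
{The quantum Hirzebruch--Riemann--Roch theorem\\ for closed symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the adelic characterization of genus-0 quantum K-theory, found by Givental and Tonita for projective manifolds, holds for every closed symplectic manifold, in its permutation-equivariant form as well. Thus the K-theoretic Gromov--Witten invariants defined by global Kuranishi charts are computed by the rational ones. The proof identifies the virtual classes of the fixed loci in the charts, and uses the Lefschetz formula on the universal curve in place of orbifold Gromov--Witten theory. As an application we prove the overconvergence conjecture of Bai, Pomerleano and Seidel: the quantum connection of every closed monotone symplectic manifold has an overconvergent Frobenius structure whose constant term is given by the $p$-adic Gamma class.
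\end{abstract}

\maketitle

\section{Motivation}

Quantum K-theory was introduced by Givental and Lee \cite{Gi1,Lee}. For a projective manifold, Givental and Tonita \cite{GT} described its genus-0 part in terms of quantum cohomology. A rational function of $q$ is a value of the K-theoretic J-function exactly when its expansions at all roots of unity pass certain cohomological tests. This {\em adelic characterization} was extended to orbifolds by Tonita and Tseng \cite{TT}. Givental \cite{Gi3} extended it to permutation-equivariant invariants and found a counterpart in all genera. These results rest on virtual structure sheaves, and so require an integrable complex structure on the target.

The tests themselves make sense for any closed symplectic manifold. Since the work of Abouzaid, McLean and Smith \cite{AMS1,AMS2}, so do the K-theoretic invariants, which are indices of Dirac operators on global Kuranishi charts. We prove that {\em the adelic characterization holds for every closed symplectic manifold}. No K\"ahler or positivity hypothesis is needed, and permutations of marked points are allowed. The precise statement is in Section 6.

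We follow the plan of \cite{GT}: apply Kawasaki's formula, and cut a curve with symmetry into a stem, legs and a tail. Two steps need new arguments. First, the fixed loci in a chart are not the standard charts of smaller moduli spaces. We therefore attach a virtual class to an arbitrary family of curves, and show that a fixed locus carries the class of the family of quotient curves (Section 3). Second, stems are handled in \cite{GT} by three quantum Riemann--Roch theorems for the algebraic stack $X\times B\ZZ_m$. We replace these by the Lefschetz formula and one elementary resummation (Sections 4 and 8).

The theorem says that certain combinations of rational Gromov--Witten invariants are integers. This has consequences which can be stated without K-theory. Bai, Pomerleano and Seidel \cite{BPS} conjectured that the quantum connection of any closed monotone symplectic manifold has an overconvergent Frobenius structure, with constant term given by Morita's Gamma function. They proved this for toric Fano manifolds and Grassmannians, and tested it numerically on some non-algebraic examples. For Calabi--Yau threefolds see \cite{BLP}. In Section 9 we prove the conjecture for all monotone manifolds. The reason behind it is that a $p$th root of unity is $p$-adically close to $1$. Frobenius structures were obtained from $q$-difference equations at roots of unity, in a different setting, by Smirnov \cite{Sm}.

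As in \cite{GT}, we treat genus $0$ and even classes only. The analysis that we quote is listed as (A1)--(A3) below.

\section{K-theoretic invariants of symplectic manifolds}

Let $(X,\omega)$ be a closed connected symplectic manifold of dimension $2N$ with a tame almost complex structure. After perturbing and rescaling, we assume that $[\omega]$ is integral. We identify $K=K^0(X)\otimes\CC$ with $H=H^{even}(X;\CC)$ by the Chern character. Degrees and dimensions are complex from now on. Thus $\deg$ acts on $H^{2j}$ by $j$, and the Adams operation $\Psi^m$ acts on cohomology by $m^{\deg}$.

Let $\M_{n,d}$ be the space of genus-0 stable maps of degree $d$ with marked points $\sigma_0,\dots,\sigma_n$. We call $\sigma_0$ the {\em root}. The cotangent lines are $L_i$, and $\psi_i=c_1(L_i)$.

Consider a smooth stack $\B=[F/G_\CC]$, where $F$ is a variety and $G$ a compact Lie group, with a projective family $\C\to F$ of marked prestable curves of genus $0$. Let $Z$ be an invariant open set in the space of pairs $(b,u)$, where $b\in F$ and $u:\C_b\to X$ is pseudoholomorphic. If $G_\CC$ acts on $Z$ properly, with finite stabilizers and compact quotient, we call $\Z=[Z/G_\CC]$ a {\em space of maps over $\B$}.

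The basic example is $\M_{n,d}$ \cite{AMS1}. Here $r=\omega\cdot d$, $G=PU(r+1)$, and $F$ consists of the marked genus-0 stable maps of degree $r$ which span $\CC P^r$. The area of $u$ on each component is required to equal the degree of that component. The stack $\B$ parametrizes prestable curves with weights on the components, and is \'etale over the stack of prestable curves. Using $G\times S_n$ gives $\M_{n,d}/S_n$.

A {\em chart} for $\Z$ is built from two choices. The first is an equivariant map $\mu:Z\to G_\CC/G\cong i\mathfrak g$. It exists by properness \cite{Ab}, and $\Z=[\mu^{-1}(0)/G]$. The second is a finite-dimensional unitary representation $W$ of $G$, mapped equivariantly to the $TX$-valued fiberwise $(0,1)$-forms on $\C\times X$ which vanish near nodes and marked points. We require $W$ to span the cokernels of the linearized operators $D_u$ along the compact set $\mu^{-1}(0)$. Let $Y$ be a small invariant neighborhood of this set in
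\[ \{(b,u,e)\ :\ e\in W,\ \ \bar\partial u+e|_{\operatorname{graph}u}=0\}, \]
and extend $\mu$ to $Y$. We use the following facts.

\medskip

(A1) {\em The map $Y\to F$ is a topological submersion with a fiberwise smooth structure and vertical tangent bundle $\ker(D_u\oplus W)$. The projection to $W$ and the evaluation maps are fiberwise smooth.} See \cite[\S4]{AMS2}, \cite{Sw}, \cite[App.~B]{Pa}.

(A2) {\em Let $\mathcal A$ be an algebraic vector bundle on $\C$. For Cauchy--Riemann operators on $u^*TX\otimes\mathcal A$ induced from $X$, possibly enlarged by a finite-dimensional space of forms, surjectivity is an open condition. Where it holds, the kernels form a continuous bundle of sections.} This is the linear part of the same gluing theorem; see also \cite{Si}. In particular, for large $W$, deforming $D_u$ to a complex-linear operator makes the vertical tangent bundle complex.

(A3) {\em After multiplication by a unitary representation, $Y$ has an invariant smooth structure whose tangent bundle is the sum of $TF$ and the vertical tangent bundle} \cite[Prop.~4.30]{AMS1}.

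\medskip

Thus $\Z$ is the zero locus of the section $(e,\xi+\mu)$, $\xi\in\mathfrak g$, of the bundle $W\oplus\mathfrak g_\CC$ over $\Y=(Y\times\mathfrak g)/G$. After stabilization $\Y$ is an almost complex orbifold. The virtual tangent bundle is
\[ T^{\vir}=\operatorname{ind}(u^*TX)+T_\B .\]
The localized Euler class of the section is $[\Z]^{\vir}$. Following \cite{AMS2}, define $\chi(\Z;E)\in\ZZ$ as the index of the Dirac operator of $\Y$ twisted by $E$ and by the Koszul complex of the section.\footnote{We combine the framed rational curves of \cite{AMS1} with the perturbations of \cite{AMS2}. The framing data which \cite{AMS2} adds to control line bundles in positive genus is not needed here.} Kawasaki's index theorem \cite{Ka} gives
\begin{equation}\label{kaw}
\chi(\Z;E)=\int_{[I\Z]^{\vir}}\ch_g(E)\,\td_g(T^{\vir}).
\end{equation}
Here $[I\Z]^{\vir}$ is the localized Euler class of the fixed part of the obstruction bundle on the inertia orbifold of $\Y$. A Chern root $x$ on which the symmetry $g$ has eigenvalue $\lambda$ contributes the summand $\lambda e^x$ to $\ch_g$. It contributes to $\td_g$ the factor $\td(x)=x/(1-e^{-x})$ if $\lambda=1$, and $1/(1-\lambda^{-1}e^{-x})$ otherwise.

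Our ground ring is a complete filtered $\CC$-algebra $\Lambda=\Lambda_0\supset\Lambda_1\supset\cdots$ containing the Novikov monomials $Q^d\in\Lambda_{\omega\cdot d}$. It has $\CC$-algebra endomorphisms $\Psi^m$ with
\[ \Psi^1=1,\qquad \Psi^m\Psi^k=\Psi^{mk},\qquad \Psi^mQ^d=Q^{md},\qquad \Psi^m\Lambda_j\subset\Lambda_{mj}. \]
All tensor products with $\Lambda$ are completed. Put $\K=K(q)\otimes\Lambda$. For $t\in K[q^{\pm1}]\otimes\Lambda_1$ define
\[ \J(t)=1-q+t+\sum_{a,n,d}\phi^a Q^d\Big\lan\frac{\phi_a}{1-qL},t(L),\dots,t(L)\Big\ran^{S_n}_{n,d}, \]
where $\phi_a,\phi^a$ are dual bases for the pairing $\int_X\td(TX)\,\alpha\beta$. Let $\L\subset\K$ be the range of $\J$.

The correlator is the average over $h\in S_n$ of the traces of $h$ on indices over $\M_{n,d}$. Precisely, write $t=\sum t_\alpha E_\alpha q^{j_\alpha}$ with $t_\alpha\in\Lambda_1$ and vector bundles $E_\alpha$. For each cycle of $h$, of length $k$, insert $\ev_i^*E_\alpha\otimes L_i^{j_\alpha}$ at all points of the cycle, multiply by $\Psi^k t_\alpha$, and sum over $\alpha$. If the $t_\alpha$ are killed by all $\Psi^k$ with $k>1$, this is the ordinary J-function of \cite{GT}. Formula \eqref{kaw} also computes traces: apply it to $\M_{n,d}/\lan h\ran$ and twist by characters.

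\section{Virtual classes of families of curves}

Proper maps between smooth stacks, such as a universal curve $\pi$ or a boundary stratum $\iota$, have Gysin classes. These pull back along $\Z\to\B$ and define the push-forwards $\pi_*$ and $\iota_*$ in cohomology used below. By $\ev_{0*}$ we mean capping with the virtual class, pushing to $X$, and applying Poincar\'e duality. For the spaces $\M_{n,d}$ themselves, statements like (b) and (c) below appear in \cite{AMS2,Hi}.

\medskip

{\tt Proposition 1.} {\em The class $[\Z]^{\vir}$ is independent of the chart and of the presentation of $\B$. It has the following properties.

{\em (a)} Let $\varphi:\B'\to\B$ be proper and quasi-finite, and let $\Z'=\Z\times_\B\B'$. Then $\varphi_*(\alpha\cap[\Z']^{\vir})=\varphi_*(\alpha)\cap[\Z]^{\vir}$. In particular, if $\varphi$ is flat of degree $k$, then $\varphi_*[\Z']^{\vir}=k[\Z]^{\vir}$.

{\em (b)} If two families are glued along marked points, the virtual class of $\Z_1\times_X\Z_2$ is the pull-back of $[\Z_1]^{\vir}\times[\Z_2]^{\vir}$ by the diagonal of $X$.

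{\em (c)} The class $[\M_{n+1,d}]^{\vir}$ is the pull-back of $[\M_{n,d}]^{\vir}$ to the universal curve.

{\em (d)} Each component of $I(\M_{n,d}/S_n)$ is a space of maps from the quotient curves $\C/g$, over the stack of weighted curves with an automorphism $g$. Its virtual class is the class occurring in \eqref{kaw}.}

\medskip

{\tt Proof.} If $W$ is enlarged to $W\oplus W'$, the old $Y$ is cut out of the new one by the fiberwise transverse equation $e'=0$. So the class is independent of $W$. Two choices of $\mu$ are joined by a homotopy along geodesics of $G_\CC/G$. By unique continuation, compactness and the Peter--Weyl theorem, $W$ can be chosen to vanish near any invariant closed subvariety of $\C$ finite over $F$. It can also be chosen so that evaluation at a given marked point is a fiberwise submersion.

Let $\B'=[F'/G'_\CC]$ be as in (a). Present it as the quotient of $F\times_\B F'$ by $G_\CC\times G'_\CC$, and pull back $W$ and $\mu$. Extend the remaining component $\mu'$, with values in $G'_\CC/G'$, to the new $Y$ in a $G'_\CC$-equivariant way. The equation $\mu'=0$ is then transverse, and imposing it leaves the orbifold $\Y\times_\B\B'$ with the induced bundle and section. When $\varphi$ is the identity, this proves independence of the presentation. In general it proves (a), because $Y\to F$ is locally a product by (A1).

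In (b), make the evaluation at the gluing point submersive. The manifold $Y$ for the glued family is then the transverse preimage of the diagonal in $Y_1\times Y_2$. In (c), the base for $\M_{n+1,d}$ is $\C$. Pull back $W$. Solutions are constant on the components contracted by forgetting $\sigma_{n+1}$, so the new $Y$ is $Y\times_F\C$.

In (d), the base is the quotient of $F^g$ by the centralizer of $g$. Since $g$ fixes the root of a tree of spheres, no power of $g$ interchanges the branches at a node. Hence $\C/g$ is a family of prestable curves, and its smooth branch points stay away from the nodes. The locus $Y^g$ consists of invariant solutions with $e\in W^g$. The first argument of the proof applies to spaces of invariant solutions too. We may therefore replace $W^g$ by a space of invariant forms which vanish near the ramification points. Such forms descend to $\C/g$. By removal of singularities, invariant solutions of the perturbed equation are exactly the pull-backs of solutions on $\C/g$. The same is true for the linear equations along the homotopy in (A2), and the Fredholm indices agree. So the two charts coincide, together with their orientations. $\square$

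\medskip

For $d=0$ the moduli spaces are unobstructed. Together with (a)--(c), this gives the string, dilaton and divisor equations and the topological recursion relations by the usual proofs. The next statement gives access to Riemann--Roch formulas.

\medskip

{\tt Proposition 2.} {\em The map $\Z\to\B$ factors continuously through an algebraic stack smooth over $\B$. The bundle $u^*TX$ and the index bundles of all $u^*TX\otimes\mathcal A$ are pulled back from algebraic ones. Hence the Grothendieck--Riemann--Roch and Lefschetz formulas for algebraic families of curves apply to them.}

\medskip

{\tt Proof.} A Hermitian connection on $TX$ makes $u^*TX$ holomorphic on each curve. Twist it by a high power of a relatively ample bundle, so that it is globally generated and has no $H^1$. By (A2) and compactness one power works over all of $\Z$, and the spaces $H^0$ form a vector bundle. A frame of $H^0$ gives a holomorphic map from the curve to a Grassmannian, and this map varies continuously. In genus $0$ the space of such maps is smooth over $F$. Its quotient by $G_\CC$ and by changes of frame is the required stack.

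Any $\mathcal A$ has an equivariant resolution $0\to\mathcal A\to\mathcal A_0\to\mathcal A_1\to0$ with $\mathcal A_0,\mathcal A_1$ as positive as we wish. The analytic index and the algebraic direct image both equal the difference of the bundles $H^0(u^*TX\otimes\mathcal A_i)$. The same argument works equivariantly on a cyclic cover of the family. Finally, $\pi_*$ and $\iota_*$ commute with the pull-back, since they come from $\B$. $\square$

\section{Twisting at marked points and nodes}

Put $\H=H((z))\otimes\Lambda$ and $\H_+=H[[z]]\otimes\Lambda$, with $\deg z=1$ and $\Psi^mz=mz$. At a node, let $\psi_-$ belong to the branch nearer to the root and $\psi_+$ to the other branch. Put $\xi=-\psi_--\psi_+$. Coefficients from $H$ are pulled back by evaluation at the relevant point.

Let $\iota_k$ be the map from the space of stable maps with a chosen set of $k$ nodes. For $A\in H[[z,w]]$ with $A(z,-z)=1$, put
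\[ \lan A\ran=\sum_{k\ge0}\iota_{k*}\prod_{\text{chosen nodes}}\frac{A(\psi_-,\psi_+)-1}{\xi}. \]
The self-intersection formula for a normal crossing divisor gives $\lan A\ran=\exp\iota_{1*}(\xi^{-1}\log A)$, so $\lan AA'\ran=\lan A\ran\lan A'\ran$. For $b\in H[[z]]$ put
\[ \delta b=\sum_{i\ge1}b(\psi_i)-b(-\psi_0)+\iota_{1*}\frac{b(\psi_-)-b(-\psi_+)}{\xi}. \]
The operator $\delta$ preserves degrees. With $R=e^{-b}$ we have
\begin{equation}\label{expdelta}
e^{\delta b}=R(-\psi_0)\,\prod_{i\ge1}R(\psi_i)^{-1}\ \big\lan R(z)^{-1}R(-w)\big\ran .
\end{equation}

Let $\Theta$ be a system of symmetric even classes on the spaces $\M_{n,d}$, with coefficients in $\Lambda_{\omega\cdot d}$. Assume that on each boundary divisor $\Theta$ restricts to the product of the classes of the two pieces. For an invertible $R\in H[[z]]$ and $\nu\in1+\xi\CC[[\xi]]$, put $A=R(z)^{-1}R(-w)\nu(-z-w)$ and
\[ \J_\Theta^{R,\nu}(t)=t+\sum_{n,d}\frac1{n!}\ev_{0*}\Big(\Theta\,\lan A\ran\,\frac{R(-\psi_0)\,\nu(-z-\psi_0)}{-z-\psi_0}\prod_{i\ge1}(R^{-1}t)(\psi_i)\Big) \]
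for $t\in H[[z]]\otimes\Lambda_1$. Write $\J_\Theta$ when $R=\nu=1$.

All this has a linear version, which we call the {\em chain version}. On $\M_{n+1,d}$ denote the last marked point by $\sigma_\infty$. Nodes separating it from the root are {\em chain nodes}, and the others are {\em side nodes}. Define $\lan A\ran^c$ and $\delta^c$ using only chain nodes and the points $\sigma_0,\sigma_\infty$. Now $\Theta$ has coefficients in $\Lambda_{n+\omega\cdot d}$, is symmetric in $\sigma_1,\dots,\sigma_n$, and need only factor at chain nodes. The same formula, with $\lan A\ran^c$ and the single insertion $(R^{-1}t)(\psi_\infty)$, defines a linear map $\S_\Theta^{R,\nu}:\H_+\to\H$.

\medskip

{\tt Proposition 3.} {\em There is an invertible change of the input $t\mapsto v$ such that $\J_\Theta^{R,\nu}(t)=R\,\J_\Theta(v)$. Likewise, $\S_\Theta^{R,\nu}\H_+=R\,\S_\Theta\H_+$.}

\medskip

{\tt Proof.} Multiply by $R(z)^{-1}$ and use
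\[ \frac{A(z,\psi_0)}{-z-\psi_0}=\frac{A(z,\psi_0)-1}{-z-\psi_0}+\frac1{-z-\psi_0}. \]
The first summand is regular in $z$. Its contribution together with $R^{-1}t$ is
\[ v=R^{-1}t+\sum_{n,d}\frac1{n!}\ev_{0*}\Big(\Theta\lan A\ran\frac{A(z,\psi_0)-1}{-z-\psi_0}\prod_i(R^{-1}t)(\psi_i)\Big). \]
In the contribution of the second summand, expand $\lan A\ran$. Cut the curve at those chosen nodes which are not separated from the root by another chosen node. By Proposition 1(a,b), the piece containing the root carries $\Theta/(-z-\psi_0)$. Each of its other special points is either a marked point or a cut, and the two possibilities add up to $v(\psi)$. The total is $\J_\Theta(v)$. The change $t\mapsto v$ is inverted by iteration in the filtration of $\Lambda$. In the chain version the argument is the same, with at most one cut. $\square$

\section{The fake theory}

Let $\omega_{\log}$ be the logarithmic dualizing bundle of the universal curve. Put
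\[ V=\pi_*\big((u^*TX-\omega_{\log}^{-1})(-\sigma_0)\big),\qquad \N=\iota_{1*}(L_-^{-1}L_+^{-1}), \]
with push-forwards in K-theory. The class $V$ is additive under gluing, and $\td(\N)=\lan\td(\xi)\ran$. Deformation theory of curves gives
\begin{equation}\label{tangent}
T^{\vir}-\ev_0^*TX=V+\N-1.
\end{equation}
Keeping only $g=1$ in \eqref{kaw} and putting $q=e^z$, we obtain
\[ \J^{\fake}(t)=1-e^z+t+\sum_{n,d}\frac{Q^d}{n!}\ev_{0*}\frac{\td(V+\N)\prod_i t(\psi_i)}{1-e^{z+\psi_0}}. \]
Let $\L^{\fake}$ be its range on $H[[z]]\otimes\Lambda_1$. By a tangent space we mean the image of $\H_+$ under the differential.

The cohomological J-function is $\J^H(v)=-z+\J_{Q^d}(v)$. For dimension reasons it converges whenever $v$ modulo $\Lambda_1$ has only terms of degree $\ge2$. By \cite{Gi2}, the string, dilaton and recursion relations imply that its tangent spaces have the form $S_\tau\H_+$ with $\tau\in H\otimes\Lambda$, where
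\[ S_\tau(z,Q)\,\alpha=\alpha+\sum_{n,d}\frac{Q^d}{n!}\ev_{0*}\frac{\ev_\infty^*\alpha\prod_{i=1}^n\ev_i^*\tau}{-z-\psi_0}. \]
They also imply $S_\tau(-z)^\dagger S_\tau(z)=1$ and $-z\partial_\alpha S_\tau=S_\tau\,(\alpha *_\tau)$. Here $\dagger$ is the adjoint for the Poincar\'e pairing and $*_\tau$ is the quantum product.

Write $\log\td(x)=\sum_{k\ge1}s_kx^k/k!$, so that $s_k=-B_k/k$. Let $\s$ multiply terms of degree $k\geq1$ by $s_k$ and kill the others. Thus $\log\td=\s\circ\ch$. Put
\[ c=\ch(TX)-1,\qquad \Delta=\exp\s\Big[\frac{c}{e^z-1}\Big]. \]
The next result is due to Coates and Givental \cite{CG2}; see \cite{Cai} for quantum Riemann--Roch with global charts. We give a proof for the virtual classes used here.

\medskip

{\tt Proposition 4.} {\em $\J^{\fake}(t)=\Delta\,\J^H(v)$ for an invertible change of the input. In particular the tangent spaces of $\L^{\fake}$ have the form $\Delta S_\tau\H_+$.}

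\medskip

{\tt Proof.} By Proposition 2, Mumford's Riemann--Roch computation (see \cite[App.~1]{CG1}) applies. With $\psi=c_1(\omega_{\log})$ it reads
\[ \ch V=\pi_*\Big((\ch TX-e^{-\psi})\frac{\psi}{e^\psi-1}\Big)+\delta\Big(\frac cz-\frac c{e^z-1}\Big). \]
Put $a(z)=z\log\Delta+z\log\td(-z)$ and $\kappa=\pi_*a(\psi)$. All terms of $a$ have degree $\geq2$. Applying $\s$ gives $\td V=e^{\kappa+\delta b}$, where $R=e^{-b}=\Delta e^{-a(0)/z}$. For a power series $v$ write $v'=(v(z)-v(0))/z$. Then $1-e^z=-zRe^{-a'}$. By \eqref{expdelta} and Proposition 3 with $\nu=\td$, we get $\J^{\fake}(t)=R\,I_1(v_1)$, where
\[ I_\lambda(v)=-ze^{-\lambda a'}+\J_{Q^de^{\lambda\kappa}}(v). \]

Differentiate $I_\lambda$ in the direction $ae^{-\lambda a'}$. This adds a marked point, which we then forget. Use $\kappa=\pi^*\kappa+a'(\psi_{n+1})$ and $v(\psi_i)=\pi^*v(\psi_i)+D_i\,\pi^*v'(\psi_i)$, where $D_i$ is the $i$th section. The new point then carries $a(\psi_{n+1})$, and the push-forward has three kinds of terms. They insert $\kappa$, or replace one $v$ by $a(0)v'$, or multiply the result by $-a(0)/z$. The unstable case contributes $-a(0)v(0)/z$. Altogether,
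\[ d_vI_\lambda\big(ae^{-\lambda a'}-a(0)v'\big)=\partial_\lambda I_\lambda-\frac{a(0)}zI_\lambda . \]
Hence $e^{-\lambda a(0)/z}I_\lambda(v_\lambda)$ is constant along the flow $\dot v=a(0)v'-ae^{-\lambda a'}$. The linear part of this flow is nilpotent, and the flow preserves the convergence condition on $v$. So $I_1(v_1)=e^{a(0)/z}\J^H(v_0)$. $\square$

\section{Adelic characterization for symplectic targets}

Let $\z$ be a primitive $m$th root of unity. There is a unique $\rho_\z\in\CC[[x,z]]$ with $\rho_\z(0,z)=1$ and
\begin{equation}\label{rho}
\frac{\rho_\z(x+z,z)}{\rho_\z(x,z)}=\frac{1-e^{-mx}}{\prod_{j=0}^{m-1}(1-\z^je^{-x-jz/m})},
\end{equation}
because the right side is a power series equal to $1$ at $z=0$. Put $\nabla_\z=\prod_x\rho_\z(x,z)$, the product over the Chern roots of $TX$. For a submodule $\T\subset\H$, let $\Psi^m\T$ denote the closed $\Lambda$-span of its image under $\Psi^m$.

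\medskip

{\tt Theorem.} {\em Let $X$ be a closed symplectic manifold, and let $f\in\K$ be congruent to $1-q$ modulo $\Lambda_1$. Then $f\in\L$ if and only if the following hold.

{\em (i)} The poles of $f$ other than $0$ and $\infty$ are roots of unity.

{\em (ii)} The expansion $f(e^z)$ lies in $\L^{\fake}$.

{\em (iii)} Let $\T$ be the tangent space to $\L^{\fake}$ at $f(e^z)$. For each $m>1$ and each primitive $m$th root of unity $\z$,}
\[ f(e^{z/m}/\z)\in\nabla_\z\,\Psi^m\T . \]

\medskip

{\tt Corollary.} {\em The genus-0 K-theoretic invariants in $\J$ do not depend on the charts. They are determined by the ring $H$, the Chern classes and the rational genus-0 Gromov--Witten invariants of $X$, through a recursion which is the same for all $X$.}

\medskip

{\tt Remarks.} (1) In the ordinary theory $\Psi^m$ kills the input. So $\T$ can be replaced by the tangent space at the expansion of $\J(0)$, as in \cite{GT}. The Adams operation in (iii) acts on $K$ as well, as in \cite{Gi3}.

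(2) Put $P=e^{-x}$ and $q=e^{z/m}/\z$. Up to a scalar, $\rho_\z$ is the asymptotic expansion of $\prod_{j\ge1}(1-P^me^{mjz})/(1-Pq^j)$. Its normalization can be checked on $\CC P^{n-1}$. There $\J(0)/(1-q)$ has coefficients $J_d(q)=\prod_{j=1}^d(1-Pq^j)^{-n}$, and \eqref{rho} says that
\[ J_{md}(e^{z/m}/\z)=\frac{\rho_\z(x,z)^n}{\rho_\z(x-dz,z)^n}\,\Psi^m\big(J_d(e^z)\big). \]
The numerator is $\nabla_\z$. The denominator acts as a differential operator in $Q$, which preserves $\Psi^m\T$.

\section{The Kawasaki strata}

Let $f=\J(t)$. Let $\I_\z$ be the part of $\coprod_{n,d} I(\M_{n,d}/S_n)$ on which $g$ acts on $L_0$ by $\z$. By \eqref{kaw}, $f=1-q+t+\sum_\z f^\z$, where
\begin{equation}\label{fzeta}
f^\z(q)=\ev_{0*}^{\I_\z}\frac{Q^d\,\td_g(T^{\vir}-\ev_0^*TX)\,\ch_g(t)}{1-q\z e^{\psi_0}}.
\end{equation}
Here $\ch_g(t)$ is a product over the cycles of marked points. A cycle of length $k$, such that $g^k$ acts on the cotangent line by $\eta$, gives $\Psi^k[t(\eta e^\psi)]$. This is because the trace of a cyclic permutation on $E^{\otimes k}$ is $\Psi^kE$ \cite{GT}. The only pole of $f^\z$ is at $1/\z$, which proves (i). Put
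\[ \tilde t(z)=\Big(t+\sum_{\eta\ne1}f^\eta\Big)(e^z),\qquad t_\z(z)=(f-f^\z)(e^{z/m}/\z). \]
Both lie in $\H_+$.

We now cut a curve in $\I_\z$, following \cite{GT}. Let $m$ be the order of $\z$. For $m=1$ the {\em stem} is the largest connected subcurve through the root on which $g$ is trivial. The remaining pieces are {\em legs}. They lie in $\I_\eta$ with $\eta\ne1$.

For $m>1$, $g$ rotates the component of the root and has a second fixed point on it. If this point is a node, and $g$ acts on its far cotangent line by $\z$, pass to the next component and repeat. We obtain a chain of spheres ending at a fixed point $\sigma_\infty$. This point is unmarked, or marked, or a node. In the last case the piece attached there is the {\em tail}, and lies in $\I_\eta$ with $\eta\neq\z$. Remove the tail. In what remains, the {\em stem} is the largest connected subcurve through the root on which $g^m$ is trivial. Its other marked points and points of attachment form free $\ZZ_m$-orbits. Along an orbit of attachment there are $m$ copies of a {\em leg}. With the automorphism $g^m$, a leg lies in $\I_\eta$ with $\eta\ne1$.

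\medskip

{\tt Proposition 5.} {\em We have $f(e^z)=\J^{\fake}(\tilde t)$. For $m>1$,
\begin{equation}\label{stem}
f(e^{z/m}/\z)=t_\z+\sum_{k,d}\frac{Q^{md}}{k!}\ev_{0*}
\frac{\td_g(\tilde V+\tilde\N)\ t_\z(\psi_\infty)\prod_{i=1}^k(\Psi^m\tilde t)(\psi_i)}{m\,(1-e^{(z+\psi_0)/m})}.
\end{equation}
The push-forward is from $\M_{k+1,d}$. The classes $\tilde V,\tilde\N$ are the classes $V,\N$ of the cyclic $m$-fold cover branched at $\sigma_0$ and $\sigma_\infty$, with all preimages of marked points marked.}

\medskip

Strictly, $\td_g(\tilde V+\tilde\N)$ lives on the space of covers. We will see in Section 8 that it is pulled back from $\M_{k+1,d}$.

\medskip

{\tt Proof.} At each node that we have cut, the stabilizer acts nontrivially on the smoothing parameter. Such nodes persist in invariant deformations, so the cutting can be done in families. Suppose the stem has $k$ special free orbits. Order them and choose a point in each. This defines an \'etale cover, of degree $m^kk!$, of the corresponding part of the stack of curves with an automorphism. The cover is the product of the stacks of stems, legs and tails. The quotient of the whole curve by $g$ is glued from the quotients of these pieces. By Proposition 1(d,a,b), the push-forward \eqref{fzeta} can be computed on the legs and the tail first, and then on the stem.

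Under gluing, $T^{\vir}-\ev_0^*TX$ is additive except for one summand $L_-^{-1}L_+^{-1}$ per node. So the $m$ copies of a leg contribute the class induced from $\lan g^m\ran$ to $\lan g\ran$ by
\[ E=T^{\vir}_{\rm leg}-\ev_0^*TX+L_-^{-1}L_+^{-1}. \]
The rank $e$ of the $g^m$-invariant part of $E$ is the relative virtual dimension of the space of legs over $X$. Since $\prod_{\lambda^m=\eta}(1-\lambda^{-1}e^{-x})=1-\eta^{-1}e^{-mx}$, we have
\begin{equation}\label{adams}
\td_g(\operatorname{Ind}E)=m^{-e}\,\Psi^m\td_{g^m}(E),\qquad \ev_{0*}\circ\, m^{-e}\Psi^m=\Psi^m\circ\ev_{0*}.
\end{equation}
The Novikov monomial and the insertions of the $m$ copies are also obtained from those of one copy by $\Psi^m$. So the legs in $\I_\eta$ contribute $\Psi^m[f^\eta(e^{\psi_-})]$. An orbit of marked points contributes $\Psi^m[t(e^{\psi})]$. The sum is $\Psi^m\tilde t$. For $m=1$ this proves the first claim.

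Let $m>1$. The cotangent lines of the stem at $\sigma_0$ and $\sigma_\infty$ have $\ch_g$ equal to $\z e^{\psi_0/m}$ and $q_\infty=e^{\psi_\infty/m}/\z$, where the $\psi$-classes are those of the quotient. A marked point at $\sigma_\infty$ contributes $t(q_\infty)$, and tails contribute $\sum_{\eta\neq\z}f^\eta(q_\infty)$. If $\sigma_\infty$ is unmarked, we mark it and subtract its tangent line from $T^{\vir}$, which contributes $1-q_\infty$. Stability is not affected: in both cases a constant last component is stable exactly when it carries a free orbit of special points. The three cases add up to $t_\z(\psi_\infty)$.

Finally, a stem is the admissible cyclic cover of its quotient. The stack of stems is smooth, and is proper and quasi-finite over the stack of quotient curves \cite{ACV}. Locally it extracts $m$th roots of the smoothing parameters of the chain nodes. Its degree is $m^{k-1}$, since there are $m^k$ choices of points and a smooth cover has $m$ automorphisms. By Proposition 1(a), the total factor is $m^{k-1}/(m^kk!)=1/(m\,k!)$. $\square$

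\section{Stems and the Lefschetz formula}

Let $\operatorname{Reg}$ be the regular representation of $\ZZ_m$.

\medskip

{\tt Proposition 6.} {\em $\td_g(\tilde V)=e^{\delta^cb}\,m^{-\rk V}\Psi^m\td(V)$, where $R=e^{-b}$ equals $\nabla_\z$ times an invertible scalar power series in $z$.}

\medskip

{\tt Proof.} Let $g^j\ne1$ and $\eta=\z^j$. The fixed locus of $g^j$ in the universal cover curve consists of $\sigma_0$, $\sigma_\infty$ and the chain nodes. On it $u^*TX-\omega_{\log}^{-1}$ has Chern character $c$, and the action is trivial. Put $\beta_\eta(z)=c/(1-\eta^{-1}e^{z/m})$, and apply the Lefschetz formula (Proposition 2).

The section $\sigma_\infty$ contributes $\beta_\eta(\psi_\infty)$. The root, where we have twisted by $-\sigma_0$, contributes
\[ \frac{c\,\eta e^{\psi_0/m}}{1-\eta e^{\psi_0/m}}=-\beta_\eta(-\psi_0). \]
A node contributes the K-theoretic push-forward of
\[ \frac{c}{(1-\eta^{-1}e^{\psi_-/m})(1-\eta e^{\psi_+/m})}=\frac{\beta_\eta(\psi_-)-\beta_\eta(-\psi_+)}{1-e^{-\xi/m}} \]
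from a boundary divisor in the stack of stems. This divisor has normal class $\xi/m$, and is $1/m$ times the pull-back of the divisor of quotient curves. By Riemann--Roch for its embedding, the denominator is replaced by $\xi$. Hence $\ch_{g^j}\tilde V=\delta^c\beta_\eta$.

Let $\chi$ be the character $g\mapsto\z$. The power series
\[ \gamma(z)=\frac{\operatorname{Reg}-\sum_{i=0}^{m-1}e^{iz/m}\chi^{-i}}{e^z-1} \]
has no invariant part, and its trace at $g^j$ is $1/(1-\eta^{-1}e^{z/m})$. The invariant part of $\tilde V$ is $V$, because $\omega_{\log}$ pulls back to $\omega_{\log}$. A virtual representation is determined by its invariant part and the traces of the nontrivial elements. Therefore
\[ \ch(\tilde V-V\otimes\operatorname{Reg})=\delta^c(c\,\gamma) \]
with coefficients in the representation ring.

Now $\log\td_g=\s_g\circ\ch$, where $\s_g$ multiplies each homogeneous isotypic component by a constant. It commutes with $\delta^c$. Together with \eqref{adams}, this gives the formula with $b=\s_g[c\gamma]$. For one Chern root put $b(x,z)=\s_g[e^x\gamma]$. Then $e^{b(x,z)-b(x+z,z)}$ is $\td_g$ of the class with Chern character $\sum_i e^{x+iz/m}\chi^{-i}-e^x\operatorname{Reg}$. This is the right side of \eqref{rho}. $\square$

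\medskip

{\tt Proof of the Theorem.} Conditions (i) and (ii) were proved in Section 7. Let $\N'$ be the part of $\N$ coming from side nodes, and put
\[ \Theta_1=Q^d\,\td(V+\N')\prod_{i=1}^k\tilde t(\psi_i),\qquad \Theta_m=m^{-\rk V}\Psi^m\Theta_1. \]
Both systems factor at chain nodes. The differential of $\J^{\fake}$ at $\tilde t$ is $\S_{\Theta_1}^{1,\td}$. So $\T=\S_{\Theta_1}\H_+$ by Proposition 3. By \eqref{tangent}, the relative dimension of $\ev_0$ is $\rk V-1$, and the kernel $1/(-z-\psi_0)$ has degree $-1$. Hence $\S_{\Theta_m}\Psi^m=\Psi^m\S_{\Theta_1}$, and
\[ \S_{\Theta_m}\H_+=\Psi^m\T. \]

Over a side node lie $m$ cyclically permuted nodes. Over a chain node lies one node, whose smoothing line is invariant and has class $\xi/m$. Thus
\[ \td_g(\tilde\N)=\Psi^m\td(\N')\ \lan\td(\xi/m)\ran^c. \]
Put $\nu(\xi)=\td(\xi/m)$. The kernel in \eqref{stem} is $\nu(-z-\psi_0)/(-z-\psi_0)$. By Proposition 6 and \eqref{expdelta}, formula \eqref{stem} says that
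\[ f(e^{z/m}/\z)=\S_{\Theta_m}^{R,\nu}(t_\z). \]
By Proposition 3 this lies in $R\,\Psi^m\T$. The scalar factor of $R$ can be dropped, since $\T$ is a $\CC[[z]]$-module by Proposition 4. This proves (iii).

Conversely, let $f$ satisfy (i)--(iii). Choose $t$ so that $f$ and $f'=\J(t)$ have the same Laurent polynomial part in their partial fraction expansions. Suppose that $f\equiv f'$ modulo $\Lambda_j$, as is true for $j=1$.

The sum in $\J^{\fake}$ is its principal part in $q-1$. Modulo $\Lambda_{j+1}$ it depends only on the regular part modulo $\Lambda_j$. So $f-f'$ has no pole at $1$ modulo $\Lambda_{j+1}$. For $m>1$, the modules in (iii) for $f$ and $f'$ agree modulo $\Lambda_{mj}\subset\Lambda_{j+1}$. Each is the image of $\H_+$ under a linear map congruent to the inclusion modulo $\Lambda_1$. So $f-f'$ has no pole at $1/\z$ modulo $\Lambda_{j+1}$ either. Hence $f\equiv f'$ modulo $\Lambda_{j+1}$, and $f=f'$ by induction. This induction, with Proposition 4, is the recursion of the Corollary. $\square$

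\section{Frobenius structures for monotone manifolds}

Let $[\omega]=c_1=c_1(TX)$. Take $\Lambda=\CC[[Q]]$ with $Q^d=Q^{c_1\cdot d}$. For a generic almost complex structure, the stable maps through three generic cycles of complementary dimension are simple, regular and transverse \cite{MS}. Near them the virtual class is the fundamental class. So our small quantum product $*$ is the classical one used in \cite{BPS}. The series $\Pi(y)=S_0(-1,y)^{-1}$ satisfies
\[ y\partial_y\Pi+(c_1*)\Pi=\Pi\,c_1,\qquad\Pi(0)=1. \]

Let $p$ be an odd prime, and let $\varpi^{p-1}=-p$. Put $\Gamma_p(TX)=\prod_x\Gamma_p(x)$, using the Taylor series at $0$ of Morita's Gamma function.

\medskip

{\tt Theorem.} {\em For every closed monotone symplectic manifold, the series
\[ \Phi(y)=\Pi(y)\ \Gamma_p(TX)\,p^{-\deg}\ \Pi(-y^p/p)^{-1} \]
converges $p$-adically for $|y/\varpi|<p^{(p-1)/p^2}$.}

\medskip

In the variable $y/\varpi$, the series $\Phi$ is the Frobenius structure with constant term $\Gamma_p(TX)p^{-\deg}$. The radius exceeds $1$, so this proves \cite[Conjecture~1.2]{BPS}. It is the radius of Dwork's exponential. We do not address the second conjecture of \cite{BPS}, on the eigenvalues of $\Phi$.

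Identify $\CC$ with $\CC_p$. Let $T(q,Q)=\sum T_n(q)Q^n$ be the differential of the ordinary J-function at $t=0$, restricted to $K$. In an integral basis its Taylor coefficients at $q=0$ are integers, since they are indices. Discard the scalar factor of $\Delta$, so that $\log\Delta$ is nilpotent. By the main theorem and Proposition 4, there is $\tau=\tau(Q)$ such that
\begin{align}
B(z,Q):=\Delta^{-1}T(e^z,Q)&=S_{\tau(Q)}(z,Q)\cdot(\text{regular}),\label{at1}\\
T(e^{z/p}/\z,Q)&=\nabla_\z\,(\Psi^p\Delta)\,p^{\deg}S_{\tau(Q^p)}(pz,Q^p)\cdot(\text{regular})\label{atp}
\end{align}
for $\z$ of order $p$. Here ``regular'' stands for a matrix power series in $z$ and $Q$.

Put $\e=q-1$ and $\hat T(q,y)=\e^{\deg}T(q,\e y)\e^{-\deg}=\sum\hat T_ny^n$. For projective manifolds, the limit in the next statement is essentially the confluence theorem of \cite{MR}.

\medskip

{\tt Proposition 7.} {\em At a root of unity of order $m$, the pole of $T_n$ has order at most $N+n/m$, and is absent if $m>n$. Moreover, $\hat T$ is regular at $q=1$, and $\hat T(1,y)=S_0(1,y)$.}

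\medskip

{\tt Proof.} Differentiate the formulas of Proposition 5 at $t=0$. A term from $\M_{k+1,d}$ is divisible by $Q^{m(c_1\cdot d+k)}$, and $c_1\cdot d+k\ge1$. Its pole has order at most $1+\dim^{\vir}\M_{k+1,d}=N+c_1\cdot d+k$. This proves the first claim.

Consider curves with an automorphism and at most one marked point besides the root. Every component of their stack has dimension $\le-1$, by induction on the cutting of Section 7. Indeed, for $m>1$ the stem has dimension $k-1$ and carries $k$ legs, and possibly a tail. For $m=1$ it has dimension $k-2$ and carries at least $k-1$ legs.

By Proposition 1(d), a component of $I\M_{1,d}$ therefore has relative dimension at most $c_1\cdot\bar d-1$ over $X$, where $\bar d$ is the degree of the quotient map. Give $Q$ degree $1$. By \eqref{fzeta}, the contribution of this component to $T(e^z,Q)$ raises the total degree by at least $c_1\cdot(d-\bar d)$. This is positive for $g\ne1$, because by stability $g$ acts nontrivially on the union of the nonconstant components. So $T$ does not lower the degree, and its degree-preserving part is $S_0(z,Q)$. $\square$

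\medskip

Let $\Xi_m$ be the cyclotomic polynomials. By Proposition 7, the product
\[ T_n(q)\prod_{j\le n}(1-q^j)\prod_{m\le n}\Xi_m(q)^N \]
has entries in $\ZZ[q]$. Fix $r$ in the value group with $|\varpi|<r<|\varpi|^{1/p}$, and let $\mathbb D$ be the disc $|\e|\le r$. On the circle $|\e|=r$ we have $|\Xi_p|=r^{p-1}$ and $|\Xi_{p^j}|=|p|$ for $j>1$. The other $\Xi_m$ with $m>1$ are units. Therefore
\begin{equation}\label{est}
|\hat T_n|\le Cn^N\varrho^{-n}\ \text{ on }|\e|=r,\qquad \varrho=(|\varpi|\,r^{p-1})^{1/p}.
\end{equation}
On a circle of radius less than $|\varpi|$ the same argument gives $|\hat T_n|\le Cn^N|\varpi|^{-n}$, and $\hat T_n$ has no poles inside it. Also $z^{\deg}\Delta z^{-\deg}$ converges for $|z|<|\varpi|$, since $|B_k|\le p$, and equals $1$ at $z=0$. Hence
\[ \hat B(z,y)=z^{\deg}B(z,zy)z^{-\deg} \]
is analytic for $|z|,|y|<|\varpi|$, and $\hat B(0,y)=S_0(1,y)$.

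We will cancel the poles of $\hat T$ in $\mathbb D$ using $B$. Define the following analytic functions on $\mathbb D$:
\[ z=p\log q,\qquad w=\frac{\Xi_p(q)-\e^{p-1}}p\in1+\e\ZZ[\e],\qquad\theta=-\frac{\e^{p-1}}{pw}. \]
We have $|z|=|q^p-1|\le|\e|r^{p-1}$, and $|p\theta z|\le r^{2p-1}<|\varpi|$. Near $q=1/\z$, the function $z$ is the coordinate used in \eqref{atp}, and $\theta=1+O(z)$.

\medskip

{\tt Proposition 8.} {\em There is an invertible meromorphic function $\mathcal G:\mathbb D\to H$ whose expansion at each primitive $p$th root of unity $1/\z$ is
\[ \nabla_\z\,(\Psi^p\Delta)\,e^{c_1\log\theta/z}. \]
The operator $\hat{\mathcal G}=\e^{\deg}\mathcal G\e^{-\deg}$ and its inverse have no other poles, and $\hat{\mathcal G}(1)=\Gamma_p(TX)^{-1}$.}

\medskip

{\tt Proof.} The prescribed expansion is a product over the Chern roots $x=sz$. The logarithm of one factor lies in $\CC[s][[z]]$ and vanishes at $s=0$. By \eqref{rho} and the definition of $\Delta$, the shift $s\mapsto s+1$ increases it by $\log\varphi$, where
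\[ \varphi(s,q)=\td(sz)\cdot\frac{p\theta}{\prod_{j=1}^{p-1}(1-q^{-j})}\cdot\prod_{j=1}^{p-1}\frac{1-q^{-j}}{1-e^{-sz}q^{-j}}. \]
These properties determine it uniquely.

Choose $\sigma>1$ with $\sigma r^p<|\varpi|$. For $|s|\le\sigma$ and $q\in\mathbb D$, each of the three factors of $\varphi$ is analytic and at distance less than $1$ from $1$. For the first factor this holds because $|sz|<|\varpi|$, and for the third because $|sz/\e|\le\sigma r^{p-1}<1$. The second lies in $\ZZ_p[[\e]]$ and has constant term $-1/(p-1)!\equiv1$ modulo $p$. Hence $\log\varphi=\sum g_k(q)s^k$ with $|g_k|\le C\sigma^{-k}$. Using Bernoulli polynomials, put
\[ \alpha(s,q)=\sum_kg_k(q)\frac{B_{k+1}(s)-B_{k+1}}{k+1},\qquad \mathcal G=\exp\sum_x\alpha(x/z,q). \]
The series $\alpha$ converges for $|s|\leq1$ and $q\in\mathbb D$. It solves the same difference equation and vanishes at $s=0$. At $1/\z$ we have $g_k=O(z^k)$, so the expansion of $\alpha$ lies in $\CC[s][[z]]$ and is the required one. The functions $\hat{\mathcal G}^{\pm1}$ are polynomials in $\e/z$ with analytic coefficients, which locates their poles.

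At $q=1$ we have
\[ \varphi=-\prod_{j=1}^{p-1}(ps+j)^{-1}=\Gamma_p(ps)/\Gamma_p(ps+p). \]
So $\alpha(s,1)=-\log\Gamma_p(ps)$. Since $\e/z\to1/p$, the last claim follows. $\square$

\medskip

{\tt Proof of the Theorem.} Homogeneity and the divisor equation give
\[ e^{\lambda c_1/z}e^{\lambda\deg}S_\tau(e^\lambda z)e^{-\lambda\deg}=S_{\tau_\lambda}(z),\qquad\tau_\lambda=e^{\lambda(\deg-1)}\tau-\lambda c_1. \]
By the differential equation for $S_\tau$, the coefficient of $\lambda^k$ in $S_\tau^{-1}S_{\tau_\lambda}$ has a pole of order at most $k$ in $z$. Modulo a power of $Q$ these orders are bounded, for dimension reasons. So we may substitute $\lambda=O(z)$, and the result is regular. Use this with $pz$ in place of $z$ and $\lambda=\log\theta$. Then \eqref{atp} becomes
\[ T(q,Q)=\mathcal G\,(p\theta)^{\deg}\,S_{\tau(Q^p)}(p\theta z,Q^p)\cdot(\text{regular}). \]
By \eqref{at1} and unitarity, the product
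\[ U=(-p\theta z)^{\deg}\,B(-p\theta z,Q^p)^\dagger\,(p\theta)^{-\deg}\,\mathcal G^{-1}\,T(q,Q)\,\e^{-\deg} \]
has no poles at the primitive $p$th roots of unity. Put $Q=\e y$. Since $\deg^\dagger=N-\deg$, we get
\[ U(q,y)=\hat B\Big(-p\theta z,\frac{w\e y^p}{z}\Big)^{\dagger}\,\Big(-\frac z\e\Big)^{\deg}\,\hat{\mathcal G}^{-1}\,\hat T(q,y). \]
This form shows that there are no other poles in $\mathbb D$. So the coefficients of $U$ in $y$ are analytic on $\mathbb D$.

On the circle $|\e|=r$ we have $|w\e/z|=r^{1-p}$. There the first factor converges for $|y|<\varrho$, the last does so by \eqref{est}, and the middle factors are bounded. By the maximum principle, applied to each coefficient, the series
\[ U(1,y)=S_0(1,y^p/p)^\dagger\,(-p)^{\deg}\,\Gamma_p(TX)\,S_0(1,y) \]
converges for $|y|<\varrho$.

We have $S_0(1,y)^\dagger=\Pi(y)$ and $S_0(1,-y)=(-1)^{\deg}\Pi(y)^{-1}(-1)^{\deg}$. Also $\Gamma_p(-x)\Gamma_p(x)=1$. Hence $U(1,-y)=\Phi(y)^{-1}(-1)^{\deg}$. The determinant of $\Phi^{-1}$ solves a first-order linear differential equation with no finite singularities, and so has no zeros. Thus $\Phi$ converges for $|y|<\varrho$ too. As $r$ tends to $|\varpi|^{1/p}$, the ratio $\varrho/|\varpi|$ tends to $p^{(p-1)/p^2}$. $\square$

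\end{document}
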